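\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{{\cal A}}
\begin{document}

\begin{center}
{\large\bf HOW LONG DOES A CHAOTIC SYSTEM REMEMBER ITS INITIAL STATE ?}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the Liouville equation with a diffusion term of order $\hbar$ for a Hamiltonian system with $n$ degrees of freedom whose motion on the energy surface is a contact flow. Take any ergodic component of positive volume with nonzero transverse Lyapunov exponents. Let $h$ be its Kolmogorov--Sinai entropy and $\lambda$ its smallest positive exponent. We prove that a distribution started at a typical point reaches equilibrium in total variation at a time between $\frac{2n-1}{2h}\ln\frac1\hbar$ and $\max\{\frac{2n-1}{2h},\frac1\lambda\}\ln\frac1\hbar$. Neither uniform hyperbolicity nor a rate of mixing is assumed. The bounds coincide for all such systems with $n=2$, and for an open set of Lyapunov spectra for every $n$. Relaxation is then abrupt, and the Gibbs entropy grows at the rate $h$ until it occurs.
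\end{abstract}

In 1914 E.~Borel noticed that a tiny displacement of matter on a distant star would almost at once spoil any prediction of the motion of molecules in a gas [1]. N.S.~Krylov later based his account of relaxation on this exponential instability [2]. In 2002 V.E.~Shemi-zadeh [3] proposed vacuum fluctuations as the source of the disturbance. He added a diffusion term of order $\hbar$ to the Liouville equation and asserted that the resulting master equation brings systems with positive Kolmogorov--Sinai entropy to equilibrium. His paper contains neither a proof nor a relaxation time.

Equations of this kind are now known to approximate open quantum systems for long times [4]. Growth of entropy at the Kolmogorov--Sinai rate was proposed on heuristic and numerical grounds in [5]. Logarithmic dissipation times for noisy toral automorphisms and Anosov maps were proved in [6]. Abrupt relaxation, or cutoff, at an ``entropic time'' is known for sparse random Markov chains [7]. Bordenave and Mathien proved cutoff for the position of a geodesic in constant negative curvature, and asked how general it is among mixing systems [8].

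The closest earlier result is that of Tao and Zworski [9]. For a contact Anosov flow with diffusion coefficient $\nu$ they bound the $L^2$ distance to equilibrium by $C\nu^{-K}e^{-\beta t}$ times the initial norm. This gives relaxation in time $O(\ln\frac1\nu)$, with an unspecified constant. The proof needs a spectral gap, and does not cover systems in which chaotic and regular motions coexist.

Below we remove the Anosov assumption, for typical initial points, and find the constant. The oscillation that we exploit is the one used for Anosov flows by Dolgopyat and Liverani [10]. Its description by a local linear model, with the decay factor $e^{-ht/2}$, is due to Tsujii and Faure--Tsujii [11]. What we add is a way of inserting large random kicks into the motion without changing its outcome. This reduces the problem to a bounded number of linear steps, and makes a spectral gap unnecessary.

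We begin with the linear model in three situations. Its points are $(u,s,c)\in\mathbb R^k\times\mathbb R^k\times\mathbb R$, the unstable, stable and flow coordinates. The form $\alpha=dc-s\cdot du$ is invariant under left multiplication for the law
$$(u,s,c)(u',s',c')=(u+u',\,s+s',\,c+c'+s\cdot u').$$
A {\it kick of sizes} $(a,b,\kappa)$ is right multiplication by a random $g=(u,s,c)$. Here $u/a$, $s/b$, $c/\kappa$ are independent, with fixed smooth radial densities supported in the unit balls. We write $g=USZ$ for its three components, and $F_\kappa$ for averaging over the shift $Z$ alone. Let $g'$ be an independent kick of sizes $(a',b',\kappa)$, and suppose that $ab$ and $a'b'$ are $o(\kappa)$. The sign $\simeq$ means that two laws differ by $o(1)$ in total variation. This is the case when one of the variables is shifted by $o(\hbox{its size})$, even if the shift depends on the other variables.

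a) No motion between the kicks. Making such shifts, we get
$$g^{-1}\simeq g\simeq SUZ,\qquad g'g\simeq gZ'\quad\hbox{if }a'=o(a),\ b'=o(b).\eqno(1)$$

b) Unstable motion between the kicks. Let it be the automorphism $\cA(u,s,c)=(Bu,B^{-1}s,c)$, with $B$ symmetric and positive. Referred to the initial moment, the two kicks amount to
$$g\,\cA^{-1}g'=(u+B^{-1}u',\ s+Bs',\ c+c'+s\cdot B^{-1}u').$$
Hence
$$g\,\cA^{-1}g'\simeq(u,Bs',c+c')\quad\hbox{if }\|B^{-1}\|a'=o(a),\ \|B^{-1}\|b=o(b').\eqno(2)$$
The sizes $a'$ and $b$ have dropped out.

c) The same motion, acting on a density that oscillates in $c$. Write $\cA^{-1}g'=U'S'Z'$. As in (1), $g\,\cA^{-1}g'\simeq SUS'U'ZZ'$. Let $R$ be convolution with the last law, composed with the filter $(I-F_{\kappa''})^k$, where $\kappa''>0$. Then
$$\|R\|^2_{L^2\to L^2}\le C\left(\frac{\kappa''}{ab'}\right)^k\frac1{\det B}.\eqno(3)$$
Indeed, take the Fourier transform in $(u,c)$, with dual variables $(\omega,\xi)$. Averaging over $U$ becomes multiplication by a fixed Schwartz function of $a(\omega+\xi s)$. Its squared norm in $L^2(ds)$ is $C(a|\xi|)^{-k}$. Averaging over $S'$ is convolution in $s$ with a density of squared norm $C/(b'^k\det B)$. The product of these two numbers is the squared Hilbert--Schmidt norm of the composition. The filter has squared modulus at most $C(\kappa''|\xi|)^k$, and the remaining factors are contractions. This proves (3).

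\medskip
We now pass to a nonlinear system with a smooth Hamiltonian ${\cal H}(x,p)$ and $n\ge2$ degrees of freedom. Let $M$ be a compact regular energy surface ${\cal H}={\cal E}$. Put $k=n-1$ and $d=\dim M=2n-1$. Let $X$ be the Hamiltonian vector field and $\varphi_t$ its flow. We assume that it is a {\it contact flow}: there is a contact form $\alpha$ on $M$ with
$$\alpha(X)=1,\qquad d\alpha(X,\cdot)=0.\eqno(4)$$
Free motion on any closed Riemannian manifold is of this kind, with $\alpha=p\,dx/2{\cal E}$. So is motion in a smooth positive definite potential homogeneous of degree $j$, with $\alpha=(jp\,dx-2x\,dp)/2j{\cal E}$. In these examples the normalized volume $m$ of $\alpha\wedge(d\alpha)^k$ is the microcanonical measure. Only (4) will be used, so everything holds for any smooth Reeb flow on a closed manifold. From now on $x$ denotes a point of $M$.

We take the master equation in the form
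$$\frac{\partial\rho}{\partial t}+X\rho=\e^2D\rho,\qquad \e^2=\frac\hbar4,\qquad L=\ln\frac1\e,\eqno(5)$$
in dimensionless units. Here $D$ is any smooth second order elliptic operator on $M$ that is symmetric and nonpositive in $L^2(m)$, with $D1=0$. In contrast with [3], the diffusion acts in all directions along $M$ and conserves energy. Let $P_t$ be the semigroup of (5), acting on measures. The Gibbs entropy of $P_t\delta_x=\rho\,m$ is ${\cal S}_x(t)=-\int\rho\ln\rho\,dm$. The norm of a measure is its total variation.

Let $h(x)$ be the sum of the positive Lyapunov exponents at $x$. By Pesin's theory [12], the set where only the exponent along $X$ vanishes is, up to a null set, a countable union of ergodic components of positive volume. Let $E$ be one of them, and $m_E$ the normalized restriction of $m$ to it. On $E$ the function $h(x)$ equals the Kolmogorov--Sinai entropy $h$ of $m_E$. Let $\lambda$ and $\lambda^+$ be the smallest and the largest positive exponents on $E$.

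\medskip\noindent
{\bf Theorem.} {\it Fix $\tau>0$ and let $\e\to0$.

(i) There are sets $\Gamma_x$ with $\sup_xm(\Gamma_x)\to0$ such that $P_{\tau L}\delta_x(\Gamma_x)\to1$ in measure on the set $\{x\in M:\tau h(x)<d\}$.

(ii) If $\tau>\tau_+=\max\{d/h,\,2/\lambda\}$, then
$$\int_E\|P_{\tau L}\delta_x-m_E\|\,dm(x)\to0.$$

(iii) If $d\lambda\ge2h$, the thresholds in (i) and (ii) coincide on $E$, and
$${\cal S}_x(\tau L)/L\to\min\{h\tau-d,\,0\}\quad\hbox{in }L^1(E).$$}

The main statement is (ii). We prove it in two stages. First we show that the distribution becomes smooth along the flow up to a scale that is a small power of $\e$. This stage determines $\tau_+$. Then we show that little additional time is needed for the larger scales. Parts (i) and (iii) are treated last.

We need three standard properties of the noise. Let $\Phi_t$ be a stochastic flow of diffeomorphisms generating (5), so that $P_t$ is the mean of the push-forward by $\Phi_t$. Then
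$$\|P_1\delta_x-P_1\delta_y\|\le\frac C\e\dist(x,y),\qquad P_1\delta_x\le C\e^{-d}m,\qquad \mathbb E\|\Phi_t-\varphi_t\|^2_{C^2}\le C\e^2,\eqno(6)$$
the last for bounded $t$. They follow from the Bismut--Elworthy--Li formula, Nash's inequality (the drift has zero divergence) and the moment bounds for stochastic flows [13]. They also hold for the transpose $P_t^*$, which corresponds to $-X$. Apply Chebyshev's inequality on $O(L)$ bounded time intervals, and then the chain rule. We obtain a constant $A_0>\lambda^+$ such that, for $1\le T\le L/2A_0$,
$$\|\varphi_{\pm T}\|_{C^2}\le Ce^{A_0T},\qquad\|\Phi_T-\varphi_T\|_{C^1}\le\e Le^{A_0T}\eqno(7)$$
with probability $1-o(1)$. We call such realizations $\Phi_T$ {\it good}.

We also need the following facts about the deterministic motion. By the theorem of Katok and Burns [14], a contact flow is Bernoulli, and so mixing, on every component such as $E$. Put
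$$\beta=1\ \hbox{ if }\lambda^+<2\lambda,\qquad\beta=\lambda/\lambda^+\ \hbox{ otherwise},$$
and fix $\lambda'<\lambda$ and $\lambda''>\lambda^+$ with $\beta\lambda''<2\lambda'$. Up to a null set, $E$ is an increasing union of compact Pesin sets [12]. On each of them, with a uniform constant $C$, the local unstable and stable manifolds $W^u(z)$, $W^s(z)$ have dimension $k$, size and mutual angle at least $1/C$, and $C^4$ norm at most $C$. Nearby local manifolds of the same kind are disjoint or locally coincide. Their holonomies between uniformly transverse sections are absolutely continuous, with Jacobians in $[1/C,C]$. For $v$ tangent to $W^u(z)$ at $y$, any $y'\in M$ and $t\ge0$,
$$|D\varphi_{-t}v|\le Ce^{-\lambda't}|v|,\qquad\dist(\varphi_{-t}y,\varphi_{-t}y')\le Ce^{\lambda''t}\dist(y,y').\eqno(8)$$
The second bound is the Lipschitz bound in Lyapunov charts. It remains true after the orbit of $y'$ leaves the charts, since their radii decay at an arbitrarily small exponential rate. The same holds for $W^s$ with time reversed. Since $\alpha$ is invariant, it vanishes on $W^u$ and $W^s$.

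Extend $d\alpha$ to a smooth pairing $\Omega$ between tangent vectors at any two points. Let $v$ in (8) be a unit vector, and let $v'$ at $y'$ satisfy $|D\varphi_{-t}v'|\le C_1e^{-\lambda't}$ for all $t\ge0$. Then
$$|\Omega(v,v')|\le CC_1\dist(y,y')^\beta.\eqno(9)$$
Indeed, $\Omega(D\varphi_{-j}v,D\varphi_{-j}v')\to0$. The pairing is invariant on the diagonal, so the $j$-th increment of this sequence is at most $CC_1\min\{1,e^{\lambda''j}\dist(y,y')\}e^{-2\lambda'j}$. Summation gives (9). This is the contact form of the familiar H\"older continuity of the invariant bundles [12].

Let us fix the constants. Write $\tau=\tau_++\gamma$. Let $p$ be the integer of Lemma 3 below, which depends only on $\beta$. Put $\gamma_1=\min\{\gamma/20p,\,1/8A_0\}$. Choose $0<\mu<\lambda$ and $0<\sigma<\frac18\min\{1,\lambda'\gamma_1\}$ so that
$$2(1+\sigma)/\mu\le2/\lambda+\gamma/2.\eqno(10)$$
Next take a large integer $N$, and last a small $\delta>0$. None of these depends on $\e$. Set
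$$t=\tau L,\quad T=\frac t{N+1},\quad P=P_T,\quad q=e^{\mu T},\quad w=e^{2A_0T},\quad r_0=\e^{1+\delta}.$$
In expressions $w^C$ the exponent does not depend on $N$ or $\delta$. So for large $N$ any quantity of the form $\zeta=w^C\e^{\sigma\beta/2}$ tends to zero.

Let $\Lambda$ be a Pesin set that grows with $L$ so slowly that its constants are at most $L$, while $m(E\setminus\Lambda)\to0$. For $z\in\Lambda$ choose measurably a chart $\Psi_z(u,s,c)$ centred at $z$ with the following properties. In it $\alpha=dc-s\cdot du$, the manifolds $W^u(z)$ and $W^s(z)$ are the $u$- and $s$-planes, and $D\Psi_z(0)$ is isometric on the $u$-plane. To construct it, start from a Darboux chart, make a linear symplectic change, and straighten the two Lagrangian graphs by two symplectic shears. Each of these maps lifts to a map preserving $\alpha$. The inverse radii and $C^2$ bounds of the charts are at most $L^C$.

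Let $B_z$ be the positive symmetric matrix with $|B_zu|=|D\varphi_TD\Psi_z(0)u|$, and let $\cA_z$ be the corresponding automorphism. By the Oseledets theorem, after removing from $\Lambda$ a set of measure $o(1)$ we have
$$q\|B_z^{-1}\|\le\e^\delta,\qquad\det B_z\ge\e^\delta e^{hT}.\eqno(11)$$

Call the sizes $(a,b,\kappa)$ {\it admissible} if
$$r_0\le a,b\le\e^\sigma,\qquad r_0\le\kappa\le\e^{3\sigma},\qquad ab\le\kappa\e^\delta,$$
and if, in the case $\lambda^+\ge2\lambda$, also $1/q\le a/b\le q$. In both cases
$$\max(a,b)\le\e^{\sigma\beta/2}\min(a,b)^{1-\beta}.\eqno(12)$$
Put $Q_r=\{|u|\le ra,\ |s|\le rb,\ |c|\le r^2\kappa\}$. Then $Q_rQ_{r'}\subset Q_{r+r'}$ and $Q_r^{-1}\subset Q_{2r}$. On these boxes the motion is described by the linear model.

\medskip\noindent
{\bf Lemma 1.} {\it Let $z,z'\in\Lambda$ and $Q=Q_{w^4}$. Let $\Phi$ be either a good $\Phi_T$, with $\cA=\cA_z$, or the deterministic flow for a time of modulus at most $\e^{2\sigma}$, with $\cA$ the identity. Suppose that $f=\Psi_{z'}^{-1}\Phi\Psi_z$ sends some $g_*\in Q$ into $Q$. Then, for an orthogonal matrix $O$ acting on both $u$ and $s$, the map $f$ differs from
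$$g\mapsto f(g_*)\cdot O\cA(g_*^{-1}g)$$
by $O(\zeta)$ in $C^1(Q)$, in the rescaled coordinates $(u/a,s/b,c/\kappa)$.}

\medskip
{\it Proof.} Replace $\Phi$ by the deterministic flow, obtaining a map $f_0$. By (7) this changes $f$ by $O(w\e)$ in $C^1$, and changes the rescaled derivative by $O(w\e^{\sigma-\delta})$. Also $f_0(g_*)\in Q_{w^C}$. The map $f_0$ preserves $\alpha$, so it has the form $(u',s',c+c')$, where $u',s',c'$ are functions of $(u,s)$. Its $C^2$ norm is at most $w$.

The image of the $u$-plane is an unstable manifold. Move its point along the flow to $(u',s',0)$, and compare with the point $(u',0,0)$ of $W^u(z')$. Then (9) gives $|\partial_us'|\le w^C|s'|^\beta$ for $s=0$. At $(u_*,0)$ we have $|s'|\le w^Cb$. By (12), $w^Cb^\beta a=o(b)$, so this bound on $s'$ persists, up to a factor 2, for $|u|\le w^4a$. Using the $C^2$ bound, and then the same argument for stable manifolds, we get on all of $Q$
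$$|\partial_us'|\le w^Cb^\beta,\qquad|\partial_su'|\le w^Ca^\beta.$$
After rescaling, both are $O(\zeta)$ by (12).

Next, $\partial_uu'=B_0+O(w^C\e^\sigma)$ with $B_0=\partial_uu'(0)$. The map $(u,s)\mapsto(u',s')$ is symplectic, so $\partial_ss'=(B_0^{T})^{-1}+O(\zeta)$. The last coordinate is determined by $dc'=s'\cdot du'-s\cdot du$. The normalization of $\Psi_{z'}$ now shows that $|B_0u|=|B_zu|+O(\zeta)|u|$, where $B_z$ is replaced by $I$ in the second case. Thus $B_0=OB_z+O(\zeta)$.

So the first two components of $f$ and of the stated affine map have rescaled derivatives within $O(\zeta)$, and they agree at $g_*$. The affine map obeys the same formula for $dc'$. Since $ab\le\kappa$, the third components also agree within $O(\zeta)$. \hfill$\square$

\medskip
For admissible sizes define a kick $G=G(a,b,\kappa)$ on $M$: the measure $G\delta_z$ is the law of $\Psi_z(g)$ if $z\in\Lambda$, and zero otherwise. Let $F_\kappa$ now denote the corresponding average along $\varphi$. The law of a kick is smooth and invariant under $O$. Hence Lemma 1 gives
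$$G'\delta_{z'}\simeq\hbox{law of }\Phi\Psi_z(g_*\,\cA^{-1}g')\qquad\hbox{if }z\in\Lambda,\ z'=\Phi\Psi_z(g_*)\in\Lambda.\eqno(13)$$
This holds uniformly for $g_*\in Q_{6w^3}$ and for sizes $a',b'$ within a factor $w$ of $a,b$. In particular, a kick does not notice a displacement of its starting point within $\Lambda$ that is smaller than all its sizes by a power of $\e$. With $\Phi$ the identity and $1\le r\le6w^3$, the lemma also gives
$$\Psi_z(Q_r)\cap\Psi_{z'}(Q_r)\ne\emptyset\quad\Longrightarrow\quad\Psi_z(Q_r)\subset\Psi_{z'}(Q_{5r}).\eqno(14)$$

To compare evolutions, identify an operator $A$ with the measure $m(dx)(A\delta_x)(dy)$ on $M\times M$. Call a family $A=A_\e$ {\it tame} if both marginals of $|A|$ are at most $Cm$, and the pairs with exactly one point in $E$ have mass $o(1)$. Tame families are bounded on $L^2$ by Schur's test. Put
$$[A]=|A|(E\times E),\qquad A\approx A'\ \hbox{ if }\ [A-A']\to0.$$
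The quantity $[A]$ is at most the Hilbert--Schmidt norm. Tameness and the relation $\approx$ between tame families are preserved by transposition and by products of a bounded number of factors. In such products all intermediate points may be assumed to lie in $\Lambda$, at a cost $o(1)$.

We shall use the following elementary fact. If positive measures on $M\times M$ have marginals at most $Cm$ and concentrate on the diagonal, then
$$\int|f(x)-f(y)|\to0\qquad\hbox{for every }f\in L^1(m).\eqno(15)$$
This follows by approximating $f$ with continuous functions. Apply it to $f=1_E$ and the pairs $(\varphi_Tx,\Phi_Tx)$. It shows that $P$ is tame, and hence so is $P_t$. The operators $F_\kappa$ are tame. So are the kicks, whose second marginals are bounded by (14). Statement (ii) now reads $P_t\approx\Pi$, where $\Pi\delta_x=1_E(x)m_E$.

The situations a) and b) give four rules. In them $G$ and $G'$ are admissible kicks with the same $\kappa$.
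\begin{itemize}
\item[(R1)] $PG(r_0,r_0,\kappa)\approx PF_\kappa$ and $PF_{r_0}\approx P$.
\item[(R2)] $G^*\approx G$. If $a'=o(a)$ and $b'=o(b)$, then $GG'\approx G'G\approx F_\kappa G$.
\item[(R3)] For $\kappa''\le\e^{2\sigma}$, the operator $F_{\kappa''}$ commutes with $G$ and $P$ up to $\approx$.
\item[(R4)] Up to $\approx$, the product $G'PG$ does not depend on $a'$ and $b$, as long as $a'/a$ and $b'/b$ stay in $[1/q,q]$.
\end{itemize}
Rule (R1) follows from the first bound in (6). Formula (13) for the deterministic flow shows that $F=F_{\kappa''}$ commutes with $G$. Lemma 1 for the identity map, together with (1), gives $G^*\approx G$ and $GG'\approx F_\kappa G$. Transposition completes (R2). Rule (R4) follows from (13), (11) and (2).

It remains to commute $F$ with $P$. Put $\hat G=G(r_0,r_0,r_0)$. Transposing (R1) for $P^*$ gives $\hat GP\approx P$. For good $\Phi_T$ and $|c|\le\e^{2\sigma}$, the points $\Phi_T\varphi_cz$ and $\varphi_c\Phi_Tz$ are $O(w\e^{1+2\sigma})$ apart by (7). The kick $\hat G$ does not notice this. So $FP\approx F\hat GP\approx\hat GFP\approx\hat GPF\approx PF$.

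Situation c) gives the following estimate.

\medskip\noindent
{\bf Lemma 2.} {\it Let $a'/a$ and $b'/b$ lie in $[1/w,w]$, and put $\Xi=(I-F_{\kappa\e^{-2\delta}})^k$. Then $G'PG\,\Xi\approx V$ for a tame $V$ with}
$$\|V\|^2_{L^2\to L^2}\le C\e^{-(2k+1)\delta}\left(\frac\kappa{ab'}\right)^ke^{-hT}.$$

{\it Proof.} Put $r=w^3$ and take a maximal disjoint family $\Psi_{z_i}(Q_r)$ with $z_i\in\Lambda$. By (14) we can partition $\Lambda$ into sets $\Lambda_i\subset\Psi_{z_i}(Q_{5r})$. By (14) and comparison of volumes, the sets $\Psi_{z_i}(Q_{6r})$ have bounded overlap. Let $R_i$ be the operator in (3), with $B=B_{z_i}$ and $\kappa''=\kappa\e^{-2\delta}$. Writing maps for their push-forwards, put
$$V=\mathbb E\Big(1_{\rm good}\sum_i\Phi_T\Psi_{z_i}R_i\Psi_{z_i}^{-1}1_{\Lambda_i}\Big).$$
Apply (13) to $G$ with the identity map, and to $G'$ with $\Phi_T$. This gives $G'PG\,\Xi\approx V$. The $i$-th term takes values supported in $\Phi_T\Psi_{z_i}(Q_{6r})$, and a good $\Phi_T$ has Jacobian $1+o(1)$. Bounded overlap and (15) therefore show that $V$ is tame and that $\|V\|\le C\max_i\|R_i\|$. Now use (3) and (11). \hfill$\square$

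\medskip
We are ready for the first stage. We claim that
$$P_t\approx P_tF_\kappa\eqno(16)$$
for $\kappa=\e^{3\sigma}$. By (R1) it holds for $\kappa=r_0$. It suffices to pass from a given $\kappa\in[r_0,\e^{3\sigma}]$ to any $\kappa'\in[\kappa,\kappa\e^{-\delta}]$, because only a bounded number of such steps is needed.

Assume (16) for $\kappa$. We may then attach to $P_t$ any fixed number of factors $F_\kappa$ and move them by (R3). With (R1) this gives
$$P_t\approx P\,G_N\,P\,G_{N-1}\cdots P\,G_0,\qquad G_j=G(a_j,b_j,\kappa),\eqno(17)$$
where all $a_j$ and $b_j$ equal $r_0$. In fact (17) holds for {\it every} admissible sequence with $a_0=b_N=r_0$ whose ratios $a_{j+1}/a_j$ and $b_{j+1}/b_j$ lie in $[1/q,q]$. To see this, cut all its sizes off at the level $r_0q^i$. One passes from level $i$ to level $i+1$ by changing one size at a time with (R4). The number of changes is bounded.

Put $\ell=\ln(1/\kappa)$ and $\kappa_1=\kappa\e^\delta$. We choose the sequence so that $a_jb_j=\kappa_1$ whenever $jT$ lies in a long interval ${\cal I}$.

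If $\lambda^+<2\lambda$, take
$$a_j=\min\{\e^\sigma,\ r_0q^j\},\qquad b_j=\min\{\e^\sigma,\ \kappa_1/a_j,\ r_0q^{N-j}\}.$$
By (10), $r_0^2q^N\ge1$. Hence $a_jb_j=\kappa_1$ as soon as both $r_0q^j$ and $r_0q^{N-j}$ are at least $\kappa_1\e^{-\sigma}$. Using (10) and $\ell\le(1+\delta)L$, we find
$$|{\cal I}|=NT-\frac2\mu\big((1+\sigma)L-\ell\big)\ge\tau_+\ell+\frac{\gamma L}3\ge\frac{(2k+1)\ell}h+\frac{\gamma L}3 .$$
On ${\cal I}$ the size $a_j$ increases by a factor at most $1/\kappa$.

If $\lambda^+\ge2\lambda$, then $h\ge(k+1)\lambda$. Take $a_j=b_j=\min\{\sqrt{\kappa_1},\,r_0q^j,\,r_0q^{N-j}\}$. Now $a_j$ is constant on ${\cal I}$, and
$$|{\cal I}|=NT-\frac{(2+\delta)L-\ell}\mu\ge\frac\ell\lambda+\frac{\gamma L}3\ge\frac{(k+1)\ell}h+\frac{\gamma L}3 .$$

Let $j_0$ and $j_1$ be the first and last indices with $jT\in{\cal I}$. In both cases
$$\kappa^{-(k+1)}\,(a_{j_1}/a_{j_0})^k\,e^{-h|{\cal I}|}\le\e^{h\gamma/3}.\eqno(18)$$

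Since $\kappa'=o(\kappa\e^{-2\delta})$, we have $I-F_{\kappa'}\approx\Xi^{j_1-j_0}(I-F_{\kappa'})$. Multiply (17) by $I-F_{\kappa'}$ on the right, and move one factor $\Xi$ to each $j$ with $j_0\le j<j_1$. For these $j$ use (R2), with a spare factor $F_\kappa$, to replace $G_j$ by $G_j'G_j$. Here $G_j'$ has the admissible sizes $(a_j\e^\delta,b_j\e^\delta,\kappa)$. The product now contains the disjoint blocks $G_{j+1}PG_j'\,\Xi$. By Lemma 2, each may be replaced by a tame operator of squared norm at most
$$\e^{-C\delta}(a_{j+1}/a_j)^ke^{-hT}.$$
The factor $G_{j_0}$ has squared Hilbert--Schmidt norm at most $C/(\kappa_1^k\kappa)$. The other factors are bounded on $L^2$. By (18), the whole product has squared Hilbert--Schmidt norm at most
$$C\e^{-CN\delta}e^{2hT}\e^{h\gamma/3}.$$
This tends to zero, because $N$ is large and $\delta$ was chosen after $N$. Thus $P_t(I-F_{\kappa'})\approx0$, and (16) is proved.

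\medskip
For the second stage we bring $P_t$ to a form in which long intervals are free of noise. Let $\kappa=\e^{3\sigma}$, and use (17) with $a_j=b_j=\min\{\e^{2\sigma},r_0q^j,r_0q^{N-j}\}$. By (10) these sizes equal $\e^{2\sigma}$ for a time at least $\gamma L/3$. Mark there $p+1$ kicks at equal intervals $2T_1$, with $\gamma_1L\le T_1\le2\gamma_1L$. Factors $F_\kappa$ may be added by (16), and those which arise are moved to the right end.

By (R2), replace each marked $G$ by $G'GG'$, where $G'$ has $a=b=\e^{2\sigma+\delta}$. Between neighbouring marked kicks there now stands a chain beginning and ending with $G'$. Lower all its sizes $a,b$ to $\e^{2\sigma+\delta}$, then to $q^{-1}\e^{2\sigma+\delta}$, and so on down to $r_0$. The inner kicks are changed by (R4). The end kicks are changed by (R2), since the marked kicks absorb them. Then (R1) and (R2) remove these kicks, and only $P_{2T_1}$ is left between the marks.

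Let $K=\exp(\e^{8\sigma}D)$ be heat smoothing at the scale $\e^{4\sigma}$. It is symmetric, and
$$\|K\delta_x-K\delta_y\|\le C\e^{-4\sigma}\dist(x,y).\eqno(19)$$
A marked kick does not notice $K$, so $G\approx GK$, and by transposition $G\approx KG$. By (7) and (19), $KP_{2T_1}K\approx K\varphi_{2T_1}K$. We arrive at
$$P_t\approx V_0YV_1Y\cdots YV_p,\qquad Y=K\varphi_{2T_1}K,$$
where the $V_i$ are products of operators $P$, $G$ and $F_\kappa$. Each factor and its transpose preserve mass on $E$ up to $o(1)$. So multiplying $\Pi$ by a factor on either side leaves it unchanged up to $\approx$. Writing $Y=\Pi+(Y-\Pi)$, we see that the mixed terms vanish:
$$P_t-\Pi\approx V_0(Y-\Pi)V_1\cdots(Y-\Pi)V_p.\eqno(20)$$

The next lemma replaces a rate of mixing. It does not involve $\e$. Recall that the Schatten class $\mathfrak S_p$ consists of the operators with $p$-summable singular values.

\medskip\noindent
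{\bf Lemma 3.} {\it Fix an integer $p>80/\beta$. For every $\eta>0$ one can attach to a point $z$, distributed by $m$ on $E$, random points $z^-,z^+\in E$ such that
$$\dist(\varphi_{\pm t}z^\pm,\varphi_{\pm t}z)\le Ce^{-\lambda't}\qquad(t\ge0),$$
and such that the distribution of $(z^-,z^+)$ is within $\eta$, in total variation, of an operator $J\in\mathfrak S_p(L^2(E))$. The marginals of $|J|$ have bounded densities.}

\medskip
{\it Proof.} Take a fixed Pesin set omitting less than $\eta/2$ of $E$, and put $z^\pm=z$ outside it. Cut this set into finitely many small pieces, which we treat separately. In a Darboux chart around one piece, the local manifolds of its points project to graphs of small slope over fixed balls in the $u$- and $s$-planes. We call these graphs plaques. If the piece is small enough, each unstable plaque crosses each stable plaque exactly once.

Label an unstable plaque by its intersection $y$ with $\{u=0\}$, and a stable plaque by its intersection $y'$ with $\{s=0\}$. A local manifold is labelled by its plaque and by its height $c$ at that intersection. The unstable manifold $(y,c)$ meets the stable manifold $(y',c+\Delta(y,y'))$, where $\Delta=\int s\cdot du$ is taken along the two plaques. Choose $z^-$ on the unstable manifold of $z$, uniformly in $u$. Choose $z^+$ independently on the stable manifold, uniformly in $s$. The holonomy Jacobians are bounded, so $z^\pm$ have bounded densities. Then (15), applied to $(\varphi_{\pm t}z,\varphi_{\pm t}z^\pm)$ as $t\to\infty$, shows that $z^\pm\in E$ almost surely.

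The labels $(y,y',c)$ of $z$ have an absolutely continuous distribution. Indeed, by stable holonomy a null set of pairs $(y,y')$ corresponds to a null subset of almost every unstable plaque. By unstable holonomy and Fubini's theorem it corresponds to a set of zero volume. Approximate the density of the labels in $L^1$ by a finite sum of products of bounded functions of $y$, $y'$ and $c$. Restricted to $E\times E$, this defines $J$.

By the Jacobian bounds, averaging over the local manifolds is a bounded operator from $M$ to the space of labels, on $L^1$, $L^2$ and $L^\infty$. Hence $J$ has bounded marginals, and it is a finite sum of products of bounded operators with
$$({\cal T}f)(y',c)=\int f\big(y,\,c-\Delta(y,y')\big)\,dy .$$
Only a bounded range of $c$ occurs, so we may regard $c$ as periodic with a large period. Then ${\cal T}$ is the direct sum, over a lattice of frequencies $\xi$, of operators ${\cal T}_\xi$ with kernels $e^{-i\xi\Delta}$. We shall show that, for $|f|,|f'|\le1$,
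$$\Big|\iint e^{-i\xi\Delta(y,y')}f(y)f'(y')\,dy\,dy'\Big|\le C(1+|\xi|)^{-\beta/20}.\eqno(21)$$
The quantity $\|{\cal T}_\xi\|_{\mathfrak S_4}^4$ is an integral over four labels. Fixing two of them leaves an integral of the form (21), so it obeys the same bound. Then $\sum_\xi\|{\cal T}_\xi\|^p_{\mathfrak S_p}<\infty$, as required.

To prove (21) for large $\xi$, define $r$ by $|\xi|=r^{-2-\beta/4}$. Divide the $(u,s)$-space into cubes of side $\sqrt r$. The plaques are Lagrangian. So (9) shows that, near one cube, all unstable tangent planes agree within $O(r^{\beta/2})$, and so do all stable ones. Tile the cube by cells of side $r$ parallel to one such pair of planes.

For a given cell, let $s(y)$ be the point where the plaque $y$ crosses the stable plane through the centre. Define $u(y')$ similarly. These maps are holonomies, so their Jacobians are bounded above and below. The pairs $(y,y')$ whose plaques cross in the cell therefore have measure $O(r^{2k})$. Up to measure $O(r^{2k+\beta/2})$, they form the product set on which $s(y)$ and $u(y')$ both lie in the cell. Cells cut by the boundaries of the cubes contribute $O(\sqrt r)$ in all.

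By Stokes' theorem, the mixed second difference of $\Delta$ is the symplectic area of a quadrilateral formed by four plaques. On the product set this quadrilateral has perimeter $O(r)$ and lies within $O(r^{1+\beta/2})$ of a parallelogram. Hence
$$\Delta(y,y')=\Delta_1(y)+\Delta_2(y')\pm d\alpha\big(s(y),u(y')\big)+O(r^{2+\beta/2}).$$
Without the error term, Plancherel's theorem in the variables $s(y),u(y')$ bounds the integral over the product set by $C|\xi|^{-k/2}r^k$. There are $O(r^{-2k})$ cells. So the left side of (21) is at most
$$C\big((|\xi|r^2)^{-k/2}+|\xi|r^{2+\beta/2}+r^{\beta/2}\big)\le Cr^{\beta/8}\le C|\xi|^{-\beta/20}.\eqno\square$$

We return to (20). By the choice of $\sigma$, $e^{-\lambda'T_1/2}=o(\e^{4\sigma})$. So, by (19), $K$ cannot distinguish the orbits of $z$ and $z^\pm$ after a time $\pm T_1/2$. For continuous $f$ it follows that
$$\|K\varphi_{T_1}1_Ef-K\varphi_{T_1/2}\,J\,\varphi_{T_1/2}1_Ef\|_{L^1}\le\eta\|f\|_\infty+o(1).$$
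If $f$ has mean zero on $E$, then $\varphi_{T_1/2}1_Ef\to0$ weakly, by mixing. Since $J$ is compact, the second term on the left tends to zero. As $\eta$ is arbitrary, the first term tends to zero in $L^1$. It is uniformly bounded, so it tends to zero in $L^2$. By density, $K\varphi_{T_1}(1_E-\Pi)\to0$ strongly on $L^2$.

A bounded family tending strongly to zero, multiplied on the right by a fixed element of $\mathfrak S_p$, tends to zero in $\mathfrak S_p$. Hence the tame family
$$Y_\eta=K\varphi_{T_1}(1_E-\Pi)\,J\,\varphi_{T_1}K$$
satisfies $\|Y_\eta\|_{\mathfrak S_p}\to0$. Lemma 3 and (19), used now at both ends, give $[Y-\Pi-Y_\eta]\le2\eta+o(1)$.

Replace the $p$ factors $Y-\Pi$ in (20), one after another, by operators $Y_{\eta_i}$. Choose each $\eta_i$ small in terms of the marginal bounds of those already inserted. The total error is then arbitrarily small in the limit. By H\"older's inequality for Schatten norms, the new product tends to zero in trace norm, and so in Hilbert--Schmidt norm. Therefore $P_t\approx\Pi$, and (ii) is proved.

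\medskip
Parts (i) and (iii) rest on the counting argument of Ruelle [15]. Divide $M$ into cells of diameter at most $r=\e L$, each containing a ball of radius $r/C$. Let $z_t$ be the random trajectory from $x$, with $x$ distributed by $m$. Let $i(t)$ be minus the logarithm of the $P_t\delta_x$-mass of the cell containing $z_t$. We claim that for $0\le\tau_1<\tau_2$
$$i(\tau_2L)\le i(\tau_1L)+h(x)(\tau_2-\tau_1)L+o(L)\quad\hbox{in probability}.\eqno(22)$$

Fix a time step $t_0$. Let $\psi(z)$ be the sum of the positive logarithms of the singular values of $D\varphi_{t_0}(z)$. The successors of a cell are the cells within distance $r$ of its image under $\varphi_{t_0}$. For small $\e$ the cell of $z$ has at most $Ce^{\psi(z)}$ successors, with $C$ independent of $t_0$. By (6), with probability $1-O(1/L)$ the trajectory passes to a successor at each of its $O(L)$ steps. A last incomplete step is treated in the same way and costs $O(1)$.

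Starting from the true distribution of cells at time $\tau_1L$, choose successors uniformly at random. Let $\nu$ be the resulting distribution at time $\tau_2L$. On the event above, the cell of $z_{\tau_2L}$ has $\nu$-mass at least $\exp\big(-i(\tau_1L)-\sum(\psi+\ln C)\big)$, the sum being taken along the trajectory. With probability at least $1-e^{-\sqrt L}$, its true mass is at least $e^{-\sqrt L}$ times its $\nu$-mass. Now each $z_t$ has law $m$, and $\psi/t_0\to h(\cdot)$ in $L^1$ as $t_0\to\infty$. Also $\mathbb E|h(z_t)-h(x)|\to0$ uniformly for $t\le\tau_2L$, by (7) and (15) on a bounded number of intervals. Letting $\e\to0$ and then $t_0\to\infty$ gives (22).

Let $\Gamma_x$ be the union of the cells of $P_{\tau L}\delta_x$-mass at least $Lr^d$. Then $m(\Gamma_x)\le C/L$, and (22) with $\tau_1=0$ proves (i).

Suppose now that $d\lambda\ge2h$ and $x\in E$. For $\tau>d/h$, part (ii) shows that $P_{\tau L}\delta_x(\Gamma_x)\to0$ in measure. Thus $i(\tau L)\ge dL-o(L)$. Counting cells shows that, for every $x$ and $t$, the event $i(t)>dL+v$ has probability at most $Ce^{-v}$. Apply (22) from $0$ to $\tau$, and, if $\tau\le d/h$, from $\tau$ to a value just above $d/h$. We obtain $i(\tau L)/L\to\min\{h\tau,d\}$ in probability. By the tail bound, the Shannon entropy $H_x(\tau L)$ of the cell distribution, divided by $L$, has the same limit in $L^1(E)$.

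It remains to compare the two entropies. Concavity gives ${\cal S}_x(t)\le H_x(t)+\ln(Cr^d)$. On the other hand, ${\cal S}_x(t)$ is the mutual information of $z_{t-1}$ and $z_t$, plus the conditional Gibbs entropy of $z_t$ given $z_{t-1}$. The second term is at least $-dL-C$ by (6). Given $z_{t-1}$, the point $z_t$ lies in a bounded number of cells except with probability $O(L^{-2})$. So the first term is at least $H_x(t)-C$. Hence ${\cal S}_x=H_x-dL+o(L)$, and the theorem is proved.

\medskip
Let us see where the condition $d\lambda\ge2h$ holds. For two degrees of freedom $d=3$ and $h=\lambda$, so it always holds. Here the theorem accounts for almost every initial point of every contact flow, however the regular and chaotic motions are interwoven. Where $h(x)=0$, the distribution stays concentrated on a vanishing volume at every fixed multiple of $\ln(1/\hbar)$. Where $h(x)>0$, it spreads abruptly over the ergodic component of $x$ at the time $\frac3{2h(x)}\ln\frac1\hbar$. This is a precise form of the alternative proposed in [3].

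For $n\ge3$ the condition says that the smallest positive exponent is at least $1-1/d$ times their mean. For example, for free motion at unit speed in sectional curvature between $-b^2$ and $-1$, the positive exponents lie in $[1,b]$. The condition then holds if $b\le(2n-3)/(2n-4)$. For $n=3$ this allows all curvatures between $-9/4$ and $-1$.

When $d\lambda<2h$, the theorem gives a logarithmic relaxation time but leaves the constant between $d/h$ and $2/\lambda$. We have not treated Hamiltonian flows without property (4), nor diffusion across energy surfaces. We have taken (5) as given, and make no claim about the physical origin of the noise.

Within these limits the question in the title has a simple answer. To leading order, a chaotic contact system with $d\lambda\ge2h$ remembers its initial state for the time
$$t_*=\frac{2n-1}{2h}\,\ln\frac1\hbar ,$$
which is the time needed to produce, at the rate $h$, all the entropy that separates it from equilibrium.

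\end{document}
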